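\documentclass[a4paper,oneside]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amssymb,mathtools,mathrsfs,geometry,hyperref}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\eps}{\varepsilon}
\renewcommand{\ge}{\geqslant}
\renewcommand{\le}{\leqslant}
\DeclareMathOperator{\R}{Re}
\DeclareMathOperator{\I}{Im}

\newtheorem{Th}{Theorem}[section]
\newtheorem{Prop}[Th]{Proposition}
\newtheorem{Lem}[Th]{Lemma}
\newtheorem{Cor}[Th]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[Th]{Definition}
\newtheorem{Claim}[Th]{Claim}
\theoremstyle{remark}
\newtheorem{Rq}[Th]{Remark}
\numberwithin{equation}{section}

\title[Radiation of unstable standing waves]{Radiation of unstable standing waves and a one-pass theorem for nonlinear Schr\"odinger equations}
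\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the radial solutions which leave a standing wave, for three-dimensional nonlinear Schr\"odinger equations with an analytic nonlinearity and a potential. We show that a bounded solution converging exponentially to a standing wave in the past either coincides with it, or sends part of its mass to infinity at positive speed. The standing wave can be any ground or excited state.

We deduce a one-pass theorem which requires neither a variational characterization nor a sign for the virial. It applies in particular to the unstable ground states of the cubic-quintic equation.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Solutions emanating from a standing wave}

We are concerned with radial solutions of
\begin{equation}\tag{NLS}\label{NLS}
i\partial_t u+\Delta u-Vu+g(|u|^2)u=0,\qquad (t,x)\in\RR\times\RR^3.
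\end{equation}
The potential $V$, which may vanish, is real, radial and smooth, and all its derivatives are $O(e^{-\sigma|x|})$ for some $\sigma>0$. The function $g:[0,+\infty)\to\RR$ is real analytic and
\begin{equation}\label{growth}
\forall s\ge0,\quad |g(s)|+s|g'(s)|\le C(s+s^2).
\end{equation}
This covers the cubic, cubic-quintic and saturable equations: $g(s)=s$, $s-s^2$ and $s/(1+s)$. A \emph{solution} on an interval $I$ is a radial function $u\in\mathscr C(I,H^1)$ which satisfies \eqref{NLS} in the sense of distributions, and conserves the mass $\|u\|_{L^2}^2$ and the energy
\[
\mathcal E(u)=\frac12\int\left(|\nabla u|^2+V|u|^2-G(|u|^2)\right)dx,\qquad G(s)=\int_0^sg.
\]

Fix $\omega>0$ and a real radial function $Q\in H^2\setminus\{0\}$ such that
\[
-\Delta Q+VQ+\omega Q=g(Q^2)Q.
\]
Then $e^{i\omega t}Q$ is a \emph{standing wave} of \eqref{NLS}. We do not assume that $Q$ is positive. It is classical that $Q$ is smooth and that, after reducing $\sigma$, all its derivatives are $O(e^{-\sigma|x|})$. We denote
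\[
d(u)=\inf_{\theta\in\RR}\|u-e^{i\theta}Q\|_{H^1}.
\]

\begin{definition}\label{def}
We say that $u$ \emph{emanates from $Q$} if, for some $\mu>0$,
\[
\|u(t)-e^{i\omega t}Q\|_{H^1}=O(e^{\mu t})\quad\text{as }t\to-\infty.
\]
We say that $u$ is \emph{non radiative} if it is defined near $+\infty$ and
\[
\forall\beta>0,\quad\liminf_{t\to+\infty}\int_{|x|>\beta t}|u(t,x)|^2\,dx=0.
\]
\end{definition}

The solutions emanating from $Q$ make up its unstable manifold. One expects that they radiate: more generally, the classification of the solutions which emit no radiation is the central difficulty in the soliton resolution conjecture, see \cite{tao}. For the ground state of the cubic equation, the situation is well understood.

\begin{Th}[Duyckaerts and Roudenko \cite{DR}; Nakanishi and Schlag \cite{NS}]\label{th_known}
Let $V=0$, $g(s)=s$ and $Q>0$. Apart from the standing wave, a solution emanating from $Q$ either scatters as $t\to+\infty$ or blows up in finite time.

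Moreover, for small $\eps>0$ there is $\delta>0$ such that no solution satisfies $d(u(t_1))\le\delta$, $d(u(t_2))\ge\eps$ and $d(u(t_3))\le\delta$ with $t_1<t_2<t_3$.
\end{Th}

The second assertion is known as the \emph{one-pass theorem}. It is the step which turns the local hyperbolic picture near $Q$ into global information \cite{NSbook}. Its proof relies on the variational characterization of $Q$, which gives a sign to the virial during the whole excursion. The same structure underlies the extensions to combined focusing powers \cite{AIKN} and to the first excited states of small mass in a potential \cite{nakanishi}. The recent descriptions of threshold dynamics in \cite{MMYZZ,YZZ} also concern ground states.

This structure is missing for general excited states. It is also missing for the unstable ground states of the cubic-quintic equation, for which blow-up is impossible and there are stable solitons to oscillate around. For the energy-critical \emph{wave} equation with a potential, Jia, Liu, Schlag and Xu \cite{JLSX} could treat excited states with the channels of energy of \cite{DKM}, but that tool depends on the finite speed of propagation. For \eqref{NLS} outside the variational setting, it was not known, to our knowledge, whether a solution can leave a standing wave and come back to it.

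Our first result is that a bounded solution on the unstable manifold always radiates.

\begin{Th}\label{th_rad}
Let $u$ be a solution of \eqref{NLS} on $\RR$ which is bounded in $H^1$ and emanates from $Q$. If $u\not\equiv e^{i\omega t}Q$, there exists $\beta>0$ such that
\begin{equation}\label{radiation}
\liminf_{t\to+\infty}\int_{|x|>\beta t}|u(t,x)|^2\,dx>0.
\end{equation}
\end{Th}

\begin{Rq}
No spectral assumption is made. In particular the forward trajectory of $u$ is not precompact in $L^2$. Hence no homoclinic or heteroclinic orbit leaves a standing wave at an exponential rate. This applies to all the nodal states of the cubic equation.
\end{Rq}

\subsection{The one-pass theorem}

We identify $\CC$ with $\RR^2$ and set $\langle v,w\rangle=\R\int v\bar w$. All function spaces consist of radial functions. The linearization of \eqref{NLS} at $e^{i\omega t}Q$ is $\partial_tv=\cL v$, where
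\[
\cL=-iL,\qquad Lv=-\Delta v+\left(V+\omega-g(Q^2)\right)v-2Q^2g'(Q^2)\R v.
\]
Spectral statements refer to the complexification of the real operator $\cL$. We assume that the lack of coercivity of the linearized energy is entirely due to hyperbolic directions:

\medskip
\noindent\textbf{(H)} \emph{On $X=\{v\in H^1:\langle v,Q\rangle=0\}$, the kernel of the quadratic form $\langle Lv,v\rangle$ is $\RR\, iQ$. Its Morse index $n\ge1$ is equal to the number of eigenvalues of $\cL$ with positive real part, counted with algebraic multiplicity.}
\medskip

\begin{Th}\label{th_onepass}
Assume \emph{(H)}. There exists $\eps_0>0$ such that for all $\eps\in(0,\eps_0]$ and $M>0$, there exist $\delta\in(0,\eps)$ and $\gamma>0$ with the following property. Let $u$ be a solution on $[t_1,t_3]$ with
\[
\sup_t\|u(t)\|_{H^1}\le M,\qquad d(u(t_1))\le\delta,
\]
and assume that $d(u(t))=\eps$ for a first time $t=t_2$. Then for all $t\in[t_2,t_3]$,
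\begin{enumerate}
\item \emph{(No return)} $d(u(t))>\delta$;
\item \emph{(Emission of a fixed amount of mass)}
$\displaystyle\int_{|x|>\gamma(t-t_2)}|u(t,x)|^2\,dx\ge\gamma$.
\end{enumerate}
If $G(s)\le Cs$ for all $s\ge0$, the bound by $M$ can be dropped. If $g(s)=s$, it can be dropped for conclusion \emph{(1)}.
\end{Th}

\begin{Rq}\label{rq_ground}
Hypothesis (H) holds with $n=1$ for every nondegenerate unstable ground state, in the following sense. Assume that $Q>0$, that the restriction $L_+$ of $L$ to real functions is invertible with one negative eigenvalue, and that
\[
\frac{d}{d\omega}\|Q\|_{L^2}^2=-2\langle L_+^{-1}Q,Q\rangle<0.
\]
On imaginary functions, $L$ is nonnegative with kernel $\RR\,iQ$. Hence the form has index $1$ and kernel $\RR\,iQ$ on $X$. In this situation $\cL$ has exactly one eigenvalue with positive real part, and it is simple \cite{grillakis,LZ}.
\end{Rq}

For $V=0$ and $g(s)=s-s^2$, there is a unique positive solution $Q_\omega$ for each $\omega\in(0,3/16)$. The operator $L_+$ is invertible with one negative eigenvalue, and the mass of $Q_\omega$ has negative derivative for small $\omega$ \cite{KOPV,LRN}. Since $G(s)\le\frac3{16}s$, we obtain

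\begin{Cor}
For the cubic-quintic equation, conclusions \emph{(1)} and \emph{(2)} hold for all radial solutions, at every frequency $\omega$ such that $\frac{d}{d\omega}\|Q_\omega\|_{L^2}^2<0$.
\end{Cor}

\begin{Rq}
For excited states, (H) is an assumption that we do not verify. Essentially, it excludes imaginary eigenvalues of negative Krein signature \cite{LZ}. Radial symmetry and the analyticity of $g$ are both used in the proofs, and we make no claim without them.
\end{Rq}

\subsection{Comments and strategy of the proof}

Our starting point is an idea of C\^ote and Friederich \cite{CF}: exponential convergence in time forces decay in space, although the speed of propagation is infinite. They integrate weighted $L^2$ identities from infinite time and improve the weight by induction. Each step costs a derivative, so that they obtain rapid decay for multi-solitons. We prove an exponential version of this principle for negative times, as a first step in showing that a non radiative solution emanating from $Q$ would decay too fast in space.

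\emph{Negative times.} We expand $u-e^{i\omega t}Q$ in powers of the unstable modes, and apply a weighted resolvent estimate to each term. For a term of degree $k$, the derivative costs $\sqrt k$ while the integration in time gains $1/k$. The estimate therefore closes with an exponential weight independent of $k$, and $u(t)$ is exponentially localized for $t$ near $-\infty$.

\emph{Positive times.} Nothing is known about the dynamics there, and the Schr\"odinger flow does not preserve exponential decay. We show that it does so, up to a subexponential factor, along non radiative solutions. After a pseudo-conformal transformation, $t=+\infty$ becomes a finite time at which the solution vanishes away from the origin. We can then apply a two-time estimate of Kenig, Ponce and Vega \cite{KPV}. The cut-off errors are controlled with the propagation observable of Graf \cite{graf}. Conformal transformations were used together with such estimates in \cite{EKPV}.

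\emph{Induction on the weight.} We can now integrate either from $-\infty$ or from $+\infty$. On the Fourier side, the two formulas are valid in overlapping complex regions. Gluing them increases the rate of spatial decay by a fixed amount. Hence $u-e^{i\omega t}Q$ decays faster than any exponential, which is not the case for the unstable modes.

Comparing the tails imposed by the two ends of time is the approach of Martel and Merle \cite{MM} to inelastic collisions for the quartic KdV equation. The principle that emitted radiation forbids a return comes from \cite{JLSX}.

Section \ref{sec_past} deals with negative times. Section \ref{sec_future} deals with positive times and proves Theorem \ref{th_rad}. Theorem \ref{th_onepass} is obtained by compactness in Section \ref{sec_onepass}. Two standard estimates are proved in the appendix.

\section{Decay of the solutions emanating from a standing wave}\label{sec_past}

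Write $u=e^{i\omega t}(Q+v)$. Then \eqref{NLS} becomes
\begin{equation}\label{eq_v}
\partial_tv=\cL v+N(v),\qquad\cL=\cL_0+\cV,\qquad\cL_0=i(\Delta-\omega).
\end{equation}
Here $\cV$ is a matrix potential whose derivatives are all $O(e^{-\sigma|x|})$, and $N(0)=0$. By \eqref{growth},
\begin{equation}\label{est_N}
|N(v)-N(\tilde v)|\le C\left(|v|+|\tilde v|+|v|^4+|\tilde v|^4\right)|v-\tilde v|.
\end{equation}
For $\kappa>0$, let $H^2_\kappa$ be the Banach algebra with norm $\sum_{|\alpha|\le2}\|e^{\kappa|x|}\partial^\alpha v\|_{L^2}$. This section is devoted to

\begin{Prop}[Exponential decay near $t=-\infty$]\label{prop_past}
Let $v$ be weakly continuous in $H^1$ and satisfy \eqref{eq_v} in the sense of distributions near $t=-\infty$, with $\|v(t)\|_{H^1}=O(e^{\mu't})$ for some $\mu'>0$.

Then there exist $\mu>0$, $\kappa\in(0,\sigma)$, $t_0\in\RR$, a finite dimensional $\cL$-invariant space $E\subset H^\infty$ and a function $\zeta:(-\infty,t_0]\to E$ such that $v\in\mathscr C((-\infty,t_0],H^2_\kappa)$ and, for $t\le t_0$,
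\[
\|v(t)\|_{H^2_\kappa}+\|\zeta(t)\|_{L^2}\le Ce^{\mu t},\qquad\|v(t)-\zeta(t)\|_{L^2}\le C\|\zeta(t)\|_{L^2}^2.
\]
\end{Prop}

\subsection{The linearized flow}

Let $S=e^{\cL}$, acting on $L^2$. By local smoothing \cite{CS}, the map $f\mapsto\cV e^{t\cL_0}f$ is compact from $L^2$ to $L^2((0,1)\times\RR^3)$. By Duhamel's formula, $S$ is thus a compact perturbation of the unitary operator $e^{\cL_0}$. Its spectrum outside the closed unit disc consists of isolated eigenvalues of finite multiplicity.

Choose $\mu\in(0,\mu')$ such that $S$ has no spectrum on $\{|z|=e^\mu\}$. Let $\Pi$ be the spectral projection for $\{|z|>e^\mu\}$, and $E$ its range. The space $E$ is finite dimensional and invariant under $e^{t\cL}$, so $E\subset H^\infty$. The eigenvalues $\lambda_1,\dots,\lambda_k$ of $\cL|_E$ satisfy $\R\lambda_j>\mu$, and there are $\mu_1<\mu<\mu_2$ such that
\begin{equation}\label{dichotomy}
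\forall t\ge0,\quad\|e^{t\cL}(1-\Pi)\|\le Ce^{\mu_1t},\qquad\|e^{-t\cL}\Pi\|\le Ce^{-\mu_2t}.
\end{equation}
These bounds hold on $L^2$, and also on the domain $H^2$ of $\cL$.

\begin{Lem}\label{lem_diff}
Let $v,\tilde v$ be weakly continuous solutions of \eqref{eq_v} on $[t,t+s]$, $0\le s\le1$, with $H^1$ norms at most $\eps$. If $\eps$ is small enough, $h=v-\tilde v$ satisfies
\[
\|h(t+s)-e^{s\cL}h(t)\|_{L^2}\le C\eps\|h(t)\|_{L^2}.
\]
\end{Lem}

\begin{proof}
Since $\cV$ is bounded, $e^{t\cL}$ satisfies the endpoint Strichartz estimates \cite{KT} on intervals of length $1$. By \eqref{est_N} and the embedding $H^1\subset L^3\cap L^6$,
\[
\|N(v)-N(\tilde v)\|_{L^1L^2+L^2L^{6/5}}\le C\eps\|h\|_{L^2L^6}<+\infty.
\]
Hence the norm of $h-e^{(\cdot-t)\cL}h(t)$ in $L^\infty L^2\cap L^2L^6$ is at most $C\eps\|h\|_{L^2L^6}$. We conclude by absorption.
\end{proof}

\subsection{From decay in time to decay in space}

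Choose $C_0$ such that all the $\lambda_j$ belong to
\[
\Sigma=\{z\in\CC:\ \R z\ge\mu,\ |z|\le C_0\R z\}.
\]
This set is stable under addition. The next lemma is a weighted resolvent estimate; its proof resembles the weighted estimates of \cite{CF}, for a single exponential in time.

\begin{Lem}\label{lem_weight}
For $\kappa\in(0,\sigma)$ small enough, the following holds for all $z\in\Sigma$.
\begin{enumerate}
\item $\|(z-\cL_0)^{-1}f\|_{H^2_\kappa}\le C|z|^{-1}\|f\|_{H^2_\kappa}$.
\item $E\subset H^2_\kappa$, and $\|(z-\cL)^{-1}f\|_{H^2_\kappa}\le C|z|^{-1}\|f\|_{H^2_\kappa}$ for $f\in H^2_\kappa\cap\ker\Pi$.
\end{enumerate}
In \emph{(2)}, the resolvent is that of the restriction of $\cL$ to $\ker\Pi$.
\end{Lem}

\begin{proof}
The complexification of $\cL_0$ is conjugate to the diagonal operator with entries $\pm i(\Delta-\omega)$. By symmetry we consider the scalar equation
\begin{equation}\label{eq_U}
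zU-i(\Delta-\omega)U=f.
\end{equation}
For $x_0>0$, let $\varphi=e^{2\kappa\min(|x|,x_0)}$, so that $|\nabla\varphi|\le2\kappa\varphi$, and set
\[
I_0^2=\int|U|^2\varphi,\qquad I_1^2=\int|\nabla U|^2\varphi,\qquad F^2=\int|f|^2\varphi.
\]
The function $Z=e^{zt}U$ solves a forced Schr\"odinger equation, and
\[
\frac d{dt}\int|Z|^2\varphi=2\I\int\bar Z\,\nabla Z\cdot\nabla\varphi+2\R\int e^{zt}f\bar Z\varphi.
\]
Integration between $-\infty$ and $0$ gives
\begin{equation}\label{I0}
(\R z)\,I_0\le2\kappa I_1+F.
\end{equation}
To control the extra derivative, multiply \eqref{eq_U} by $\bar U\varphi$, integrate and take the imaginary part. We get $I_1^2\le|z|I_0^2+2\kappa I_1I_0+FI_0$. If $\kappa^2\le\mu$, it follows that
\[
I_1\le C\left(|z|^{1/2}I_0+|z|^{-1/2}F\right).
\]
On $\Sigma$ we have $\R z\ge C_0^{-1}\mu^{1/2}|z|^{1/2}$. For small $\kappa$, \eqref{I0} therefore yields $|z|I_0\le CF$. Let $x_0\to+\infty$. The argument does not use radial symmetry, so it applies to the derivatives of $U$ as well. This proves (1).

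The potential $\cV$ maps $H^2$ to $H^2_\kappa$. Applying (1) successively along the Jordan chains gives $E\subset H^2_\kappa$. Finally let $U=(z-\cL)^{-1}f$ with $f\in\ker\Pi$. By \eqref{dichotomy}, $\|U\|_{H^2}\le C|z|^{-1}\|f\|_{H^2}$. Since $(z-\cL_0)U=f+\cV U$, (2) follows from (1).
\end{proof}

\subsection{Proof of Proposition \ref{prop_past}}

\emph{Step 1: an invariant graph in $H^2_\kappa$.} We use power series, as in the classical construction of analytic invariant manifolds (see \cite{CFL}). We look for a map $\Phi$ from a neighborhood of $0$ in $E$ to $\ker\Pi$, vanishing to second order at $0$, such that
\begin{equation}\label{graph}
D\Phi(\zeta)\big(\cL\zeta+\Pi N(\zeta+\Phi(\zeta))\big)=\cL\Phi(\zeta)+(1-\Pi)N(\zeta+\Phi(\zeta)).
\end{equation}
Given $\eps_1>0$, choose coordinates $\zeta\in\CC^k$ on the complexification of $E$ such that $\cL|_E=\operatorname{diag}(\lambda_j)+A$, where $A$ is strictly triangular and $\max_i\sum_j|A_{ij}|\le\eps_1$. For a series $\Phi=\sum\Phi_\alpha\zeta^\alpha$ and $\rho>0$, set
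\[
\|\Phi\|_j=\sum_\alpha|\alpha|^j\rho^{|\alpha|}\|\Phi_\alpha\|_{H^2_\kappa},\qquad j=0,1.
\]
On series with coefficients in $\ker\Pi$ and $|\alpha|\ge2$, define $(\mathcal R\Psi)_\alpha=(\alpha\cdot\lambda-\cL)^{-1}\Psi_\alpha$. We have $\alpha\cdot\lambda\in\Sigma$ and $|\alpha\cdot\lambda|\ge\mu|\alpha|$. So Lemma \ref{lem_weight} gives $\|\mathcal R\Psi\|_1\le C_1\|\Psi\|_0$, where $C_1$ depends neither on $\eps_1$ nor on $\rho$. Equation \eqref{graph} reads
\begin{equation}\label{fixed}
\Phi=\mathcal R\Big[(1-\Pi)N(\zeta+\Phi)-D\Phi\,\big(A\zeta+\Pi N(\zeta+\Phi)\big)\Big].
\end{equation}

As $g$ is analytic, $N$ is a power series in the two components of $v$. It starts at degree two, and its coefficients of degree $l$ are bounded by $C^l$ in $W^{2,\infty}$. The norm $\|\cdot\|_0$ is submultiplicative up to a constant. Hence, on the ball $\|\Phi\|_1\le\rho$ with $\rho$ small, the map $\Phi\mapsto N(\zeta+\Phi)$ is bounded by $C\rho^2$ and is $C\rho$-Lipschitz for $\|\cdot\|_0$. Moreover, for a $\CC^k$-valued series $Y$,
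\[
\|D\Phi\,Y\|_0\le\rho^{-1}\|\Phi\|_1\max_j\|Y_j\|_0.
\]
The right-hand side of \eqref{fixed} therefore has norm at most $C_1(\eps_1+C\rho)\rho$, and Lipschitz constant at most $C_1(\eps_1+C\rho)$. Choosing $\eps_1$ small, then $\rho$ small, we obtain a fixed point.

The operator $\Phi\mapsto D\Phi\,\cL\zeta-\cL\Phi$ is triangular and invertible on homogeneous polynomials of each degree $\ge2$ with values in $\ker\Pi$. So \eqref{graph} has only one formal solution, and $\Phi$ is real on the real space $E$.

\emph{Step 2: $v$ lies on the graph.} For $t_0$ negative enough, solve
\[
\zeta'=\cL\zeta+\Pi N(\zeta+\Phi(\zeta)),\qquad\zeta(t_0)=\Pi v(t_0).
\]
Since $\R\lambda_j>\mu$, the solution exists for $t\le t_0$, and $\|\zeta(t)\|_{L^2}\le C\|v(t_0)\|_{L^2}e^{\mu(t-t_0)}$. By \eqref{graph}, $\tilde v=\zeta+\Phi(\zeta)$ solves \eqref{eq_v}. It satisfies the estimates of the proposition, so it remains to show that $h=v-\tilde v$ vanishes.

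Let $h_n=h(t_0-n)$ and $K=\sup_{n\ge0}e^{\mu n}\|h_n\|_{L^2}$, which is finite. By Lemma \ref{lem_diff}, $h_{n-1}=Sh_n+e_n$ with $\|e_n\|_{L^2}\le C\eps\|h_n\|_{L^2}$, where $\eps\to0$ as $t_0\to-\infty$. Using $\Pi h_0=0$ and \eqref{dichotomy}, we get
\[
\Pi h_n=-\sum_{l=1}^nS^{l-n-1}\Pi e_l,\qquad(1-\Pi)h_n=\sum_{l>n}S^{l-n-1}(1-\Pi)e_l.
\]
Hence $K\le C\eps K$, and $K=0$. By Lemma \ref{lem_diff} again, $h=0$ on $(-\infty,t_0]$. \qed

\medskip
We shall also need that the elements of $E$ do not decay too fast.

\begin{Claim}\label{claim_lower}
There exist $c,b_0>0$ such that for all $Y\in E$ and $R\ge1$,
\[
\|Y\|_{L^2(|x|>R)}\ge ce^{-b_0R}\|Y\|_{L^2}.
\]
\end{Claim}

\begin{proof}
Let $p$ be the characteristic polynomial of $\cL|_E$, and $y(r)=rY(r)$ with $r=|x|$. The equation $p(\cL)Y=0$ is a differential system
\[
y^{(2k)}=\sum_{j<2k}B_j(r)y^{(j)}
\]
on $(0,+\infty)$, whose coefficients are bounded for $r\ge1$. Set $J(r)=\sum_{j<2k}|y^{(j)}(r)|$. By uniqueness for this system, $J(1)$ is a norm on $E$. By Gronwall's lemma, $J(1)\le Ce^{b_0R}J(R)$. Finally, the system and interpolation on $(R,R+1)$ give $J(R)\le C\|y\|_{L^2(R,R+1)}$.
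\end{proof}

\section{Decay of the non radiative solutions}\label{sec_future}

In view of the compactness argument of Section \ref{sec_onepass}, we allow weak solutions.

\begin{definition}
A radial distribution solution $u$ of \eqref{NLS} on $I$, weakly continuous in $L^2$, is \emph{$M$-admissible} if one of the following holds:
\begin{enumerate}
\item[(a)] $\sup_I\|u(t)\|_{H^1}\le M$;
\item[(b)] $g(s)=s$, $\sup_I\|u(t)\|_{L^2}\le M$ and $\sup_t\int_{I\cap[t,t+1]}\|\nabla u\|_{L^2}^2\le M^2$.
\end{enumerate}
\end{definition}

We will prove the following form of Theorem \ref{th_rad}.

\begin{Prop}[Rigidity]\label{prop_rigid}
Let $u$ be $M$-admissible on $\RR$, non radiative, and emanating from $Q$. Then $u(t)=e^{i\omega t}Q$ for all $t$ near $-\infty$.
\end{Prop}

Set $\psi(t,r)=ru(t,r)$ and $m(t)=1+\|\nabla u(t)\|_{L^2}$. The norms of $m$ in $L^2(t,t+1)$ are uniformly bounded, and
\begin{equation}\label{eq_psi}
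i\partial_t\psi+\partial_r^2\psi+W\psi=0\quad\text{for }r>0,\qquad W=g(|u|^2)-V.
\end{equation}
Since $\|\partial_r\psi\|_{L^2}\le\|\nabla u\|_{L^2}$, we have
\begin{equation}\label{strauss}
|\psi(t,r)|^2\le2m(t)\|\psi(t)\|_{L^2(r,+\infty)}.
\end{equation}
In case (a), $u$ is therefore bounded for $r\ge1$. In both cases,
\begin{equation}\label{cubic}
|g(s)|+s|g'(s)|\le Cs\quad\text{for }0\le s\le\sup_{t,\,r\ge1}\left(|u|^2+Q^2\right),
\end{equation}
and $|W|\le Cm(t)r^{-2}$ for $r\ge1$. From now on, constants may depend on $M$.

\subsection{A propagation estimate}

Let $\beta>0$. Fix a smooth convex function $\Theta$ which vanishes on $(-\infty,\beta]$, such that $\Theta''$ has compact support and $\Theta''\ge1$ on $[2\beta,3\beta]$. For $T\ge\max(1,1/\beta)$ and $t\ge0$, denote $\tau=t+T$, $y=r/\tau$, and
\[
\cM(t)=\int\left(\Theta(y)-y\Theta'(y)\right)|\psi|^2\,dr+2\I\int\Theta'(y)\,\bar\psi\,\partial_r\psi\,dr.
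\]
Both weights are bounded and supported in $\{r\ge\beta\tau\}$.

\begin{Lem}\label{lem_graf}
Let $u$ be $M$-admissible on an interval $[0,t_*)$. In the sense of distributions,
\begin{equation}\label{graf}
\cM'(t)=\frac1\tau\int\Theta''(y)\,|2\partial_r\psi-iy\psi|^2\,dr+O\left(m(t)\tau^{-3}\right),
\end{equation}
with a constant depending on $\beta$ and $M$ but not on $T$. If $r\psi(0)\in L^2$, then $\|r\psi(t)\|_{L^2}\le C(1+t)$, and
\begin{equation}\label{Z}
\cM=(\tau Z)',\qquad\text{where }Z(t)=\int\Theta(y)|\psi|^2\,dr.
\end{equation}
\end{Lem}

\begin{proof}
Let $j=\I(\bar\psi\,\partial_r\psi)$. From \eqref{eq_psi},
\[
\partial_t|\psi|^2=-2\partial_rj,\qquad\partial_tj=-2\partial_r|\partial_r\psi|^2+\tfrac12\partial_r^3|\psi|^2+|\psi|^2\partial_rW.
\]
On $\{r\ge1\}$ we have $\psi\in L^2_{\rm loc}(dt;H^1)$ and $W\psi\in L^2_{\rm loc}(dt;L^2)$. The integrated forms of these identities are thus justified by mollification in $r$.

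With $a_R=\min((r-1)_+,R)$, the first identity gives $\frac d{dt}\|a_R\psi\|_{L^2}\le2m(t)$. Letting $R\to+\infty$, we get the bound on $r\psi$. With the weight $a=\tau\Theta(r/\tau)$, it gives \eqref{Z}.

Next, $\cM=\int a_t|\psi|^2+2\int a_rj$, and so
\[
\cM'=\int\left(a_{tt}|\psi|^2+4a_{tr}j+4a_{rr}|\partial_r\psi|^2\right)-\int a_{rrrr}|\psi|^2+2\int a_r|\psi|^2\partial_rW.
\]
Since $(a_{tt},a_{tr},a_{rr})=\tau^{-1}\Theta''(y)\,(y^2,-y,1)$, the first integral is the main term of \eqref{graf}. The second one is $O(\tau^{-3})$, and so is the contribution of $V$. Finally, let $G_1(s)=\int_0^ss'g'(s')\,ds'$. The contribution of $g$ is
\[
2\int a_rr^2\,\partial_r\big(G_1(|u|^2)\big)\,dr=-2\int\partial_r(r^2a_r)\,G_1(|u|^2)\,dr.
\]
By \eqref{cubic} and \eqref{strauss}, it is bounded by $C\int_{r\ge\beta\tau}r|u|^4\,dr\le Cm(t)\tau^{-3}$.
\end{proof}

We identify $\cM$ with its continuous representative. It is given by the defining formula on any interval where $u$ is continuous in $H^1$.

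\subsection{Exponential decay for positive times}

\begin{Prop}\label{prop_future}
Let $u$ be $M$-admissible on $[0,+\infty)$ and non radiative. Assume that $u\in\mathscr C([0,1],H^1)$ and that $e^{\kappa|x|}u(0)\in L^2$ for some $\kappa>0$. Then for all $\eps>0$, there is $C_\eps$ such that
\[
\forall t\ge0,\quad\|e^{\kappa|x|/2}u(t)\|_{L^2}\le C_\eps e^{\eps t}.
\]
\end{Prop}

We rely on the following result. The finiteness of the left-hand side is part of its conclusion.

\begin{Lem}[Kenig, Ponce and Vega {\cite[Lemma 2.1]{KPV}}]\label{lem_KPV}
There exist $\eps_*,C_*>0$ with the following property. Let $f\in\mathscr C([0,1],L^2(\RR))$ solve $i\partial_sf+\partial_x^2f=Pf+H$, with $\|P\|_{L^1L^\infty}\le\eps_*$ and $H\in L^1L^2$. Then for every $\Lambda\in\RR$,
\[
\sup_{0\le s\le1}\|e^{\Lambda x}f(s)\|_{L^2}\le C_*\left(\|e^{\Lambda x}f(0)\|_{L^2}+\|e^{\Lambda x}f(1)\|_{L^2}+\|e^{\Lambda x}H\|_{L^1L^2}\right).
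\]
\end{Lem}

\begin{proof}[Proof of Proposition \ref{prop_future}]
Fix $\beta>0$, and let $T$ be large. The constants below depend on $\beta$ and $u$, but not on $T$.

\emph{Step 1: we show that}
\begin{equation}\label{flux}
\int_0^{+\infty}\int_{2\beta\le y\le3\beta}|2\partial_r\psi-iy\psi|^2\,dr\,dt\le CT.
\end{equation}
Let $\mathcal P=\tau^2Z'=\tau\cM-\tau Z$. Then $|\mathcal P(0)|\le CT$ and, by Lemma \ref{lem_graf},
\begin{equation}\label{P}
\mathcal P'=\tau\cM'=\int\Theta''(y)\,|2\partial_r\psi-iy\psi|^2\,dr+O\left(m\tau^{-2}\right).
\end{equation}
We have $0\le Z\le C\tau^{-1}\|r\psi\|_{L^2}\|\psi\|_{L^2(r>\beta t)}$. As $u$ is non radiative, $\liminf_{t\to+\infty}Z=0$. So $Z$ is not eventually strictly increasing, and $\liminf_{t\to+\infty}\mathcal P\le0$. Integrating \eqref{P} gives \eqref{flux}.

\emph{Step 2: localization.} Let $\chi$ be smooth, with $0\le\chi\le1$, $\chi=0$ on $(-\infty,2\beta]$ and $\chi=1$ on $[3\beta,+\infty)$. The function $f=\chi(y)\psi$, extended by $0$ to $r\in\RR$, satisfies $i\partial_tf+\partial_r^2f=Pf+H$, where
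\[
P=-W\mathbf 1_{y>2\beta},\qquad H=\frac{\chi'(y)}\tau\left(2\partial_r\psi-iy\psi\right)+\frac{\chi''(y)}{\tau^2}\psi.
\]
For $T\ge T_\beta$, with $T_\beta$ large enough,
\[
\int_0^{+\infty}\|P\|_{L^\infty}\,dt\le C\int_0^{+\infty}m\tau^{-2}\,dt\le\frac CT\le\eps_*.
\]
By \eqref{flux} and the Cauchy-Schwarz inequality, $\int_0^{+\infty}\|H\|_{L^2}\,dt\le C$. By Duhamel's formula, $f$ is continuous in $L^2$ and $\|f(t)\|_{L^2}$ has a limit as $t\to+\infty$. This limit is $0$, because $u$ is non radiative.

\emph{Step 3: pseudo-conformal transformation.} Define $\tilde f$ on $[0,1)\times\RR$ by
\[
f(t,r)=\Big(\frac{\sqrt T}\tau\Big)^{1/2}e^{ir^2/(4\tau)}\,\tilde f\Big(1-\frac T\tau,\ \frac{\sqrt T\,r}\tau\Big).
\]
It solves an equation of the same form. The transformation preserves the $L^2$ norm of the solution, the $L^1L^\infty$ norm of the potential and the $L^1L^2$ norm of the source. By Step 2, $\tilde f$ extends continuously to $s=1$ with $\tilde f(1)=0$.

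We apply Lemma \ref{lem_KPV} with $\Lambda=\kappa\sqrt T$. In the original variables, the weight is $e^{\kappa Ty}$. It equals $e^{\kappa r}$ at $t=0$, and it is at most $e^{3\kappa\beta T}$ on the support of $H$. Hence
\[
\sup_{t\ge0}\|e^{\kappa Ty}f(t)\|_{L^2}\le Ce^{3\kappa\beta T}.
\]
The same bound holds for $\psi-f$, which is supported in $\{y\le3\beta\}$. For $t\le T$ we have $Ty\ge r/2$. Taking $T=\max(t,T_\beta)$, we obtain
\[
\|e^{\kappa r/2}\psi(t)\|_{L^2}\le Ce^{3\kappa\beta t}.
\]
As $\beta$ is arbitrary, the proposition follows.
\end{proof}

\subsection{The key ingredient: improvement of the weight}

Let $u$ be as in Proposition \ref{prop_rigid}, and apply Proposition \ref{prop_past}. After a translation in time and a change of phase, we can assume that $t_0=1$. Let $\chi_1$ be smooth, with $0\le\chi_1\le1$, $\chi_1=0$ on $(-\infty,1]$ and $\chi_1=1$ on $[2,+\infty)$. Define on $\RR\times\RR$
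\[
w=u-e^{i\omega t}Q,\qquad\phi=\chi_1(r)\,rw,\qquad F=i\partial_t\phi+\partial_r^2\phi.
\]
For $b>0$, we consider the property
\begin{equation}\tag{$\mathbf B(b)$}
\forall\eps\in(0,\mu),\quad\sup_{t\in\RR}\,e^{-\eps t}\|e^{br}\phi(t)\|_{L^2}<+\infty.
\end{equation}
Set $\kappa_1=\kappa/2$. Propositions \ref{prop_past} and \ref{prop_future} show that $\mathbf B(\kappa_1)$ holds.

\begin{Prop}\label{prop_induction}
For every $b>0$, $\mathbf B(b)\Rightarrow\mathbf B(b+\kappa_1)$.
\end{Prop}

\begin{proof}
Let $b'=b+\kappa_1$. We first observe that the source is better localized than $\phi$.

\begin{Claim}\label{claim_source}
For all $\eps\in(0,\mu)$, $\displaystyle A_\eps:=\int_\RR e^{-\eps t}\|e^{b'r}F(t)\|_{L^2}\,dt<+\infty$.
\end{Claim}

Indeed, write $F=F_1+F_2$ with $F_1=2\chi_1'\partial_r(rw)+\chi_1''rw$. The term $F_1$ is supported in $1\le r\le2$. Its $L^2$ norm is at most $Ce^{\mu t}$ for $t\le0$, and $Cm(t)$ for $t\ge0$. By \eqref{cubic},
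\[
|F_2|\le C\left(|V|+Q^2+|u|^2\right)|\phi|.
\]
By \eqref{strauss} and $\mathbf B(\kappa_1)$, for every $\eps'>0$ and $r\ge1$,
\[
|V|+Q^2+|u|^2\le C_{\eps'}\,m(t)\,e^{\eps'\max(t,0)}e^{-\kappa_1r}.
\]
We now use $\mathbf B(b)$, with an exponent in $(\eps,\mu)$ for $t\le0$, and with the exponent $\eps'<\eps/2$ for $t\ge0$. The claim follows.

\medskip
Let $\hat\phi(t,\xi)=\int e^{-i\xi r}\phi(t,r)\,dr$. Since $\phi$ and $F$ are supported in $\{r\ge1\}$, $\hat\phi(t,\cdot)$ is holomorphic for $\I\xi<b$, and $\hat F(t,\cdot)$ is holomorphic for $\I\xi<b'$. For $0<\I\xi<b$,
\begin{equation}\label{ode}
\partial_t\big(e^{i\xi^2t}\hat\phi\big)=-ie^{i\xi^2t}\hat F,\qquad|e^{i\xi^2t}|=e^{-t\I(\xi^2)}.
\end{equation}
In the strip $\mathcal D=\{0<\I\xi<b'\}$, define
\begin{align*}
\phi_-(t,\xi)&=-i\int_{-\infty}^te^{i\xi^2(s-t)}\hat F(s,\xi)\,ds&&\text{on }\mathcal D_-=\mathcal D\cap\{\I(\xi^2)<\mu\},\\
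\phi_+(t,\xi)&=i\int_t^{+\infty}e^{i\xi^2(s-t)}\hat F(s,\xi)\,ds&&\text{on }\mathcal D_+=\mathcal D\cap\{\I(\xi^2)>0\}.
\end{align*}
By Claim \ref{claim_source}, these integrals converge and are holomorphic in $\xi$.

Let $\xi\in\mathcal D_\pm$ with $\I\xi<b$. By $\mathbf B(b)$, $e^{i\xi^2t}\hat\phi(t,\xi)\to0$ as $t\to\pm\infty$. Integrating \eqref{ode} from $\pm\infty$, we get $\phi_\pm=\hat\phi$ at such points. Now the set
\[
\mathcal D_-\cap\mathcal D_+=\{0<\I\xi<b',\ 0<2\R\xi\,\I\xi<\mu\}
\]
is connected and meets $\{\I\xi<b\}$. Hence $\phi_-=\phi_+$ on the whole of it. Therefore $\hat\phi(t,\cdot)$ extends holomorphically to $\mathcal D=\mathcal D_-\cup\mathcal D_+$.

Fix $\eps\in(0,\mu)$. We use $\phi_-$ where $\I(\xi^2)\le\eps$, and $\phi_+$ elsewhere. In both cases,
\[
e^{-\eps t}|\hat\phi(t,\xi)|\le\int_\RR e^{-\eps s}|\hat F(s,\xi)|\,ds.
\]
By Minkowski's inequality and Plancherel's theorem, the $L^2$ norm of $\hat\phi(t,\cdot)$ on every horizontal line of $\mathcal D$ is at most $\sqrt{2\pi}A_\eps e^{\eps t}$. The Paley-Wiener theorem gives $\|e^{b'r}\phi(t)\|_{L^2}\le A_\eps e^{\eps t}$, which is $\mathbf B(b')$.
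\end{proof}

\subsection{Rigidity: proofs of Proposition \ref{prop_rigid} and Theorem \ref{th_rad}}

By induction, $\mathbf B(b)$ holds for all $b>0$. Take $b=3b_0$, with $b_0$ as in Claim \ref{claim_lower}. Together with Proposition \ref{prop_past}, we get for $t\le0$ and $R\ge2$
\[
ce^{-b_0R}\|\zeta(t)\|_{L^2}\le\|\zeta(t)\|_{L^2(|x|>R)}\le C_2e^{-3b_0R}+C_3\|\zeta(t)\|_{L^2}^2.
\]
If $\zeta(t)$ is small and nonzero, we can choose $R\ge2$ such that $ce^{-b_0R}=2C_3\|\zeta(t)\|_{L^2}$. This yields $\|\zeta(t)\|_{L^2}^2\le C\|\zeta(t)\|_{L^2}^3$, which fails for small $\zeta(t)$. Since $\zeta(t)\to0$ as $t\to-\infty$, both $\zeta(t)$ and $v(t)$ vanish near $-\infty$. Proposition \ref{prop_rigid} is proved.

Now let $u$ be as in Theorem \ref{th_rad}. If \eqref{radiation} fails for every $\beta$, then $u$ is non radiative, so that $u=e^{i\omega t}Q$ near $-\infty$. By Lemma \ref{lem_diff} and continuity in $H^1$, this equality extends to all times. \qed

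\section{No return to the standing wave}\label{sec_onepass}

Assume (H). Let $E_\pm$ be the spectral subspaces of $\cL$ for $\{\pm\R z>0\}$, and $\Pi_\pm$ the associated projections. They have finite rank, they are given by scalar products with functions of $H^\infty$, and $\Pi_\pm(iQ)=0$. We denote by $|\cdot|$ a norm on $E_\pm$. Paragraph \ref{app_coer} shows that
\begin{equation}\label{coer}
\|v\|_{H^1}^2\le C\langle Lv,v\rangle+C'\left(|\Pi_+v|^2+|\Pi_-v|^2+\langle v,Q\rangle^2+\langle v,iQ\rangle^2\right).
\end{equation}

\subsection{Exit from a neighborhood of the standing wave}

When $d(u)$ is small, let $\theta=\arg\int uQ$ and write
\[
u=e^{i\theta}(Q+v).
\]
Then $\langle v,iQ\rangle=0$ and $d(u)\le\|v\|_{H^1}\le Cd(u)$. The following lemma is a form of the usual ejection argument \cite{NS}.

\begin{Lem}\label{lem_exit}
There exist $\eps_0,\mu,C>0$ such that the following holds. Let $u$ be a solution with $d(u(t))\le\eps\le\eps_0$ on $[t_1,t_2]$, and $d(u(t_*))\le\delta$ for some $t_*\in[t_1,t_2]$. Then on $[t_1,t_2]$,
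\begin{enumerate}
\item $|\theta'-\omega|\le C\|v\|_{H^1}$ and $\|v\|_{H^1}\le C\left(|\Pi_+v|+|\Pi_-v|+\delta\right)$;
\item $\|v(t)\|_{H^1}\le C\delta e^{C|t-t_*|}$;
\item if $t_*=t_1$, then $\|v(t)\|_{H^1}\le C\left(\eps e^{\mu(t-t_2)}+\delta\right)$.
\end{enumerate}
\end{Lem}

\begin{proof}
We can assume that $\delta\le\eps$. Let $\nu(t)=\|v(t)\|_{H^1}$. We have
\[
\partial_tv=\cL v+N(v)-i(\theta'-\omega)(Q+v),\qquad\|N(v)\|_{H^{-1}}\le C\nu^2.
\]
The scalar product with $iQ$ gives $|\theta'-\omega|\le C\nu$. Consequently,
\begin{equation}\label{modes}
(\Pi_\pm v)'=\cL\Pi_\pm v+O(\nu^2).
\end{equation}
The mass and the action $\mathcal A=\mathcal E+\frac\omega2\|\cdot\|_{L^2}^2$ are conserved, and
\[
\mathcal A(u)-\mathcal A(Q)=\tfrac12\langle Lv,v\rangle+O(\nu^3),\qquad\|u\|_{L^2}^2-\|Q\|_{L^2}^2=2\langle v,Q\rangle+O(\nu^2).
\]
Comparing with the time $t_*$, we get $\langle Lv,v\rangle\le C(\delta^2+\nu^3)$ and $|\langle v,Q\rangle|\le C(\delta+\nu^2)$. So \eqref{coer} implies (1). Then (2) follows from \eqref{modes} and Gronwall's lemma.

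For (3), choose $\mu>0$ such that $\R\lambda>2\mu$ for all the eigenvalues $\lambda$ of $\cL|_{E_+}$. Integrate \eqref{modes} from $t_1$ for $\Pi_-v$, and from $t_2$ for $\Pi_+v$. With (1), this gives
\[
\nu(t)\le C\delta+C\eps e^{2\mu(t-t_2)}+C\eps\int_{t_1}^{t_2}e^{-2\mu|t-s|}\nu(s)\,ds.
\]
Divide by $\eps e^{\mu(t-t_2)}+\delta$ and take the supremum in $t$. For small $\eps_0$, the last term is absorbed.
\end{proof}

\subsection{Proof of Theorem \ref{th_onepass}}

If $G(s)\le Cs$, the conservation laws bound the $H^1$ norm of every solution with $d(u(t_1))\le1$. So the assertion about this case follows from the general one.

We argue by contradiction, taking $\delta=\gamma=1/n$. We obtain solutions $u_n$ on $[-T_n,t_n]$, with $t_n\ge0$ and $d(u_n(-T_n))\le1/n$, such that $0$ is the first time at which $d(u_n)=\eps$. Along a subsequence, one of the following holds for all $n$:
\[
\text{(i)}\quad d(u_n(t_n))\le\frac1n,\qquad\qquad\text{(ii)}\quad\int_{|x|>t_n/n}|u_n(t_n)|^2\,dx<\frac1n.
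\]
In the general statement, the $u_n$ are bounded by $M$ in $H^1$. In the assertion on $g(s)=s$, we are in case (i) and Lemma \ref{lem_virial} applies. In all cases, the $u_n$ are $M$-admissible for a fixed $M$, and $u_n(t_n)$ is bounded in $H^1$.

By Lemma \ref{lem_exit} (2), $T_n\to+\infty$. We also have $t_n\to+\infty$. In case (i), this follows from the same lemma, applied after the last time at which $d(u_n)=\eps$. In case (ii), it holds because the mass of a bounded sequence of $H^1$ cannot concentrate at the origin. In both cases,
\begin{equation}\label{no_mass}
\forall\beta>0,\quad\int_{|x|>\beta t_n}|u_n(t_n)|^2\,dx\to0.
\end{equation}

\emph{Step 1: passing to the limit.} Write $u_n=e^{i\theta_n}(Q+v_n)$ on $[-T_n,0]$. After a change of phase, $\theta_n(0)=0$. Lemma \ref{lem_exit} gives
\begin{equation}\label{exit_n}
|\theta_n'-\omega|+\|v_n(t)\|_{H^1}\le C\Big(\eps e^{\mu t}+\frac1n\Big),\qquad|\Pi_+v_n(0)|+|\Pi_-v_n(0)|\ge c\eps-\frac1n.
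\end{equation}

On compact time intervals, $u_n$ is bounded in $L^\infty L^2\cap L^2H^1$, and $\partial_tu_n$ is bounded in $L^{4/3}H^{-2}$. Along a subsequence, $u_n(t)\rightharpoonup u(t)$ in $L^2$ for every $t$, and $u_n\to u$ in $L^2_{\rm loc}(\RR\times\RR^3)$. The sequence is locally bounded in $L^6_{t,x}$ in case (a), and in $L^{10/3}_{t,x}$ in case (b). So the nonlinear term converges in $L^1_{\rm loc}$, and $u$ is $M$-admissible on $\RR$.

Moreover, for $R\ge1$,
\[
\Big|\frac d{dt}\int\chi_1(|x|/R)|u_n|^2\,dx\Big|\le\frac CR\|\nabla u_n\|_{L^2}.
\]
Integrating from a large negative time and using \eqref{exit_n}, we see that no mass is lost at spatial infinity as $n\to+\infty$. Thus
\begin{equation}\label{strong}
u_n\to u\quad\text{in }L^2_{\rm loc}(\RR,L^2(\RR^3)).
\end{equation}

By \eqref{exit_n} again, we can assume that $\theta_n$ converges locally uniformly on $(-\infty,0]$ to a function $\theta$ with $|\theta'-\omega|\le C\eps e^{\mu t}$. Let $\theta_\infty$ be the limit of $\theta(t)-\omega t$ at $-\infty$. Then $|\theta_\infty|\le C\eps$, and
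\begin{equation}\label{limit}
\forall t\le0,\quad\|e^{-i\theta_\infty}u(t)-e^{i\omega t}Q\|_{H^1}\le C\eps e^{\mu t}.
\end{equation}
In particular $e^{-i\theta_\infty}u$ emanates from $Q$. By Proposition \ref{prop_past} and the moment bound of Lemma \ref{lem_graf}, $|x|u(0)\in L^2$.

\emph{Step 2: $u$ is non radiative.} Fix $\beta>0$ and $T=\max(1,1/\beta)$. Let $\cM_n$ and $\cM$ be the observables of $u_n$ and $u$. By \eqref{no_mass} and the $H^1$ bound on $u_n(t_n)$, we have $\cM_n(t_n)\to0$. Integrating \eqref{graf} on $[t,t_n]$,
\[
\cM_n(t)\le\cM_n(t_n)+C\tau^{-2}.
\]
By \eqref{strong} and the weak convergence of $\nabla u_n$, $\cM_n\to\cM$ in the sense of distributions. Hence $\cM\le C\tau^{-2}$. By \eqref{Z}, $\tau Z$ is bounded, so $Z(t)\to0$. Since $\Theta$ is bounded from below by a positive constant on $[3\beta,+\infty)$, the mass of $u(t)$ in $\{|x|>4\beta t\}$ tends to $0$. This holds for every $\beta>0$.

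\emph{Step 3: conclusion.} Proposition \ref{prop_rigid} shows that $u(t)=e^{i(\omega t+\theta_\infty)}Q$ near $-\infty$. For small $\eps_0$, \eqref{limit} and Lemma \ref{lem_diff} extend this equality up to $t=0$. Thus
\[
v_n(0)\rightharpoonup(e^{i\theta_\infty}-1)Q.
\]
As $\langle v_n(0),iQ\rangle=0$ and $\theta_\infty$ is small, we have $\theta_\infty=0$. So $\Pi_\pm v_n(0)\to0$, which contradicts \eqref{exit_n}. \qed

\appendix
\section{Appendix}

\subsection{Proof of estimate \eqref{coer}}\label{app_coer}

The map $v\mapsto\bar v$ anticommutes with $\cL$, so that $\dim E_\pm=n$. We have $\cL^*Q=L(iQ)=0$, and so $E_\pm\subset X$. From $\cL^*(iv)=-i\cL v$, we see that the range of $\Pi_\pm^*$ is $iE_\mp=LE_\mp$. Therefore
\[
\ker\Pi_\pm=\{v:\ \langle Lv,w\rangle=0\text{ for all }w\in E_\mp\}.
\]
It follows that the form $\langle Lv,v\rangle$ vanishes on $E_+$ and on $E_-$, and is nondegenerate on $E_+\oplus E_-$. Its signature on this space is thus $(n,n)$.

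The orthogonal complement of $E_+\oplus E_-$ in $X$, for this form, is
\[
X_c=X\cap\ker\Pi_+\cap\ker\Pi_-.
\]
By (H), the form is nonnegative on $X_c$, with kernel $\RR\,iQ$. It is a compact perturbation of $\|\nabla v\|_{L^2}^2+\omega\|v\|_{L^2}^2$, so it is coercive on $X_c\cap(iQ)^\perp$. This subspace is defined by the vanishing of the linear forms which appear in \eqref{coer}. Projecting on it, we obtain \eqref{coer}.

\subsection{An a priori bound for the cubic equation}

\begin{Lem}\label{lem_virial}
Let $g(s)=s$ and $M_0>0$. There is $M$ such that every solution on $[t_1,t_3]$ with $\|u(t_1)\|_{H^1}\le M_0$ and $\|u(t_3)\|_{H^1}\le M_0$ is $M$-admissible.
\end{Lem}

\begin{proof}
We use the localized virial of Ogawa and Tsutsumi \cite{OT}. Let $a$ be smooth and radial, with $a=|x|^2/2$ for $|x|\le1$, $\partial_r^2a\le1$, and $\nabla a$ compactly supported. Set $P=\I\int\bar u\,\nabla a\cdot\nabla u$. Then
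\[
P'=2\int\partial_r^2a\,|\partial_ru|^2-\frac12\int\Delta a\,|u|^4-\int\Big(\frac12\Delta^2a+\nabla a\cdot\nabla V\Big)|u|^2.
\]
By \eqref{strauss}, $\int_{|x|>1}|u|^4\le C(1+\|\nabla u\|_{L^2})$. By the conservation laws, $\|u\|_{L^4}^4=2\|\nabla u\|_{L^2}^2+O(1)$. Hence
\[
P'\le2\|\nabla u\|_{L^2}^2-\frac32\|u\|_{L^4}^4+C\left(1+\|\nabla u\|_{L^2}\right)\le C-\frac12\|\nabla u\|_{L^2}^2,
\]
where the constants depend on $M_0$. Since $|P|\le C\|\nabla u\|_{L^2}$, there is $K>\max(|P(t_1)|,|P(t_3)|)$, depending only on $M_0$, such that $P'<0$ whenever $|P|\ge K$.

If $P(t)\le-K$ at some time, then $P(t_3)\le-K$. If $P(t)\ge K$ at some time, then $P(t_1)\ge K$. Both are excluded, so $|P|\le K$ on $[t_1,t_3]$. Integrating the bound on $P'$ over intervals of length at most $1$ gives the result.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AIKN} T. Akahori, S. Ibrahim, H. Kikuchi and H. Nawa. Global dynamics above the ground state energy for the combined power-type nonlinear Schr\"odinger equations with energy-critical growth at low frequencies. \emph{Mem. Amer. Math. Soc.} 272, 2021.

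\bibitem{CFL} X. Cabr\'e, E. Fontich and R. de la Llave. The parameterization method for invariant manifolds I. \emph{Indiana Univ. Math. J.} 52, 2003.

\bibitem{CS} P. Constantin and J.-C. Saut. Local smoothing properties of dispersive equations. \emph{J. Amer. Math. Soc.} 1, 1988.

\bibitem{CF} R. C\^ote and X. Friederich. Spatial decay of multi-solitons of the generalized Korteweg-de Vries and nonlinear Schr\"odinger equations. arXiv preprint, 2022.

\bibitem{DKM} T. Duyckaerts, C. Kenig and F. Merle. Classification of radial solutions of the focusing, energy-critical wave equation. \emph{Camb. J. Math.} 1, 2013.

\bibitem{DR} T. Duyckaerts and S. Roudenko. Threshold solutions for the focusing 3D cubic Schr\"odinger equation. \emph{Rev. Mat. Iberoam.} 26, 2010.

\bibitem{EKPV} L. Escauriaza, C. Kenig, G. Ponce and L. Vega. Hardy's uncertainty principle, convexity and Schr\"odinger evolutions. \emph{J. Eur. Math. Soc.} 10, 2008.

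\bibitem{graf} G. M. Graf. Asymptotic completeness for $N$-body short-range quantum systems: a new proof. \emph{Comm. Math. Phys.} 132, 1990.

\bibitem{grillakis} M. Grillakis. Linearized instability for nonlinear Schr\"odinger and Klein-Gordon equations. \emph{Comm. Pure Appl. Math.} 41, 1988.

\bibitem{JLSX} H. Jia, B. Liu, W. Schlag and G. Xu. Generic and non-generic behavior of solutions to defocusing energy critical wave equation with potential in the radial case. \emph{Int. Math. Res. Not.}, 2017.

\bibitem{KT} M. Keel and T. Tao. Endpoint Strichartz estimates. \emph{Amer. J. Math.} 120, 1998.

\bibitem{KPV} C. Kenig, G. Ponce and L. Vega. On unique continuation for nonlinear Schr\"odinger equations. \emph{Comm. Pure Appl. Math.} 56, 2003.

\bibitem{KOPV} R. Killip, T. Oh, O. Pocovnicu and M. Vi\c san. Solitons and scattering for the cubic-quintic nonlinear Schr\"odinger equation on $\RR^3$. \emph{Arch. Ration. Mech. Anal.} 225, 2017.

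\bibitem{LRN} M. Lewin and S. Rota Nodari. The double-power nonlinear Schr\"odinger equation and its generalizations: uniqueness, non-degeneracy and applications. \emph{Calc. Var. Partial Differential Equations} 59, 2020.

\bibitem{LZ} Z. Lin and C. Zeng. Instability, index theorem, and exponential trichotomy for linear Hamiltonian PDEs. \emph{Mem. Amer. Math. Soc.} 275, 2022.

\bibitem{MMYZZ} Z. Ma, C. Miao, K. Yang, X. Zhang and J. Zheng. Threshold and below-threshold dynamics for the energy-critical NLS: the higher-kinetic-energy regime. arXiv:2610.22447, 2026.

\bibitem{MM} Y. Martel and F. Merle. On the nonexistence of pure multi-solitons for the quartic gKdV equation. \emph{Int. Math. Res. Not.}, 2015.

\bibitem{nakanishi} K. Nakanishi. Global dynamics above the first excited energy for the nonlinear Schr\"odinger equation with a potential. \emph{Comm. Math. Phys.} 354, 2017.

\bibitem{NSbook} K. Nakanishi and W. Schlag. \emph{Invariant manifolds and dispersive Hamiltonian evolution equations}. European Mathematical Society, 2011.

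\bibitem{NS} K. Nakanishi and W. Schlag. Global dynamics above the ground state energy for the cubic NLS equation in 3D. \emph{Calc. Var. Partial Differential Equations} 44, 2012.

\bibitem{OT} T. Ogawa and Y. Tsutsumi. Blow-up of $H^1$ solution for the nonlinear Schr\"odinger equation. \emph{J. Differential Equations} 92, 1991.

\bibitem{tao} T. Tao. A (concentration-)compact attractor for high-dimensional non-linear Schr\"odinger equations. \emph{Dyn. Partial Differ. Equ.} 4, 2007.

\bibitem{YZZ} K. Yang, C. Zeng and X. Zhang. The uniqueness of the ground state and the dynamics of nonlinear Schr\"odinger equation with inverse square potential. arXiv:2603.10338, 2026.

\end{thebibliography}

\end{document}
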